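\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Om}{\Omega}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\Gt}{\mathcal G_{\rm tan}}
\newcommand{\Gn}{\mathcal G_{\rm nor}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\dS}{\operatorname{div}_S}
\newcommand{\gS}{\nabla_S}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
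\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Global exact controllability of the $N$-dimensional Navier-Stokes system with $N-1$ tangential controls on an arbitrary part of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a viscous incompressible fluid which sticks to the wall of a smooth bounded domain of $\R^2$ or $\R^3$ can be driven from any state to rest, or to any regular trajectory, in any time, by sliding an arbitrarily small piece of the wall along itself. The data need not be small and no fluid crosses the boundary. The same is true with one scalar control acting in the normal direction.
\end{abstract}

\noindent{\bf Subject Classification:} 35Q30, 93B05, 93C20, 76D10, 76D55

\noindent{\bf Keywords:} Navier-Stokes system, global controllability, tangential controls, boundary layers, steady streaming

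\section{Introduction}

Let $\Om\subset\R^N$, with $N=2$ or $3$, be a bounded connected open set with $C^\infty$ boundary, and let $\nu$ be its \emph{inward} unit normal. We fix a time $T>0$ and a nonempty relatively open set $\Gamma\subset\partial\Om$, both as small as we wish, and we write $Q=\Om\times(0,T)$ and $\Sigma=\partial\Om\times(0,T)$.

The system under study is
\begin{equation}\label{eq:NS}
\left\{\begin{array}{ll}
y_t-\Delta y+(y\cdot\nabla)y+\nabla p=0&\mbox{ in }Q,\\
\nabla\cdot y=0&\mbox{ in }Q,\\
y=g&\mbox{ on }\Sigma,\\
y(0)=y^0&\mbox{ in }\Om,
\end{array}\right.
\end{equation}
where the control $g$ vanishes outside $\Gamma\times(0,T)$.

Our aim is to control \eqref{eq:NS} globally, that is, for initial data of any size, under the constraint
$$g\cdot\nu\equiv0.$$
Only $N-1$ scalar controls are then left. The set $\Gamma$ moves like the lid of a driven cavity, and the container stays closed.

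The reduction of the number of controls has mostly been studied for small data and distributed controls. Local null controllability with $N-1$ components was obtained in \cite{FGIP2} when the control domain touches the boundary. Carre\~no and Guerrero \cite{CG} proved it for an arbitrary control domain, building on the result of \cite{CorGue} for the Stokes system (see \cite{CFS} for the optimal cost). Coron and Lissy \cite{CL} then showed that, thanks to the nonlinear term, one component is enough when $N=3$. Tangential boundary controls have been used for local stabilization, see \cite{BLT}.

The global problem was raised by J.-L.~Lions \cite{Lions}, with all the components of the control available. It was solved on manifolds without boundary and for $\Gamma=\partial\Om$ in \cite{CF,FI}. For Navier slip conditions it was solved by Coron, Marbach and Sueur \cite{CMS}, after \cite{Coron}. With the no-slip condition on $\partial\Om\setminus\Gamma$, the closest results are those of \cite{GIP,CMSZ,LSZ}. They concern special geometries and require a small additional force inside the fluid. The usual strategy in this subject is to flush the fluid through the control region, and this is impossible when $g\cdot\nu\equiv0$.

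We will need the classical spaces
$$V=\{y\in H^1_0(\Om)^N:\ \nabla\cdot y=0\},\qquad H=\mbox{the closure of $V$ in }L^2(\Om)^N.$$
A solution is called strong if it belongs to $L^2(0,T;H^2(\Om)^N)\cap H^1(0,T;L^2(\Om)^N)$. We can now state the main result.

\begin{Theorem}\label{teo:main}
Let $T>0$ and let $\Gamma\subset\partial\Om$ be open and nonempty. Let $\overline y$ be a strong solution on $(0,T)$ of the Navier-Stokes system with zero boundary values, for instance $\overline y\equiv0$. Then, for every $y^0\in V$, there is a control $g\in C^\infty_c(\Gamma\times(0,T))^N$ with
$$g\cdot\nu\equiv0$$
for which \eqref{eq:NS} has a strong solution, smooth in $\overline\Om\times(0,T]$, satisfying
$$y(T)=\overline y(T).$$
The same conclusion can also be reached with a control $g=v\nu$, where $v\in C^\infty_c(\Gamma\times(0,T))$ is scalar and $\int_\Gamma v(t)\,dS=0$ for all $t$.
\end{Theorem}

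\begin{Corollary}\label{cor:approx}
For all $y^0,y^1\in V$ and $\ve>0$, there is a control of each of these two types for which \eqref{eq:NS} has a strong solution with $\|y(T)-y^1\|_V<\ve$.
\end{Corollary}

\begin{Remark}
Thus Lions' question has a positive answer even for an impermeable wall. The set $\Gamma$ need not meet every connected component of $\partial\Om$. For $N=3$, the existence of a strong solution up to time $T$ is part of the conclusion. If $y^0$ is only in $H$, one obtains a controlled weak solution by following an uncontrolled Leray solution until a small time at which it belongs to $V$. Our controls oscillate on many scales, and we do not estimate their size for large data.
\end{Remark}

The proof uses oscillating boundary layers as actuators. Seen from the interior, such a layer changes the boundary condition. This lets us enlarge the set of available boundary data three times.
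\begin{itemize}
\item A tangential wave travelling along $\Gamma$ carries a mean mass flux inside its layer. Where this flux varies, the outer flow sees suction or blowing. Hence tangential data on $\Gamma$ can imitate all data on $\Gamma$.
\item Oscillating normal data on $\Gamma$ create a potential flow in $\Om$, and therefore a Stokes layer on the whole wall. The outer flow sees a slip velocity. Hence data on $\Gamma$ can imitate tangential data on $\partial\Om$.
\item By the first mechanism again, tangential data on $\partial\Om$ can imitate all data on $\partial\Om$. With these, a Galilean transformation gives approximate controllability.
\end{itemize}
A layer of thickness $\delta$ will have amplitude $\beta/\delta$. We can prove that it is stable only for small $\beta$, and its effect is then of order $\beta^2$. The key point is that the threshold on $\beta$ depends neither on $\delta$ nor on the flow to which the layer is added. An effect of any size is therefore obtained from finitely many layers, each much thinner than the preceding one. To reach the target exactly, we repeat a quantitative form of the construction on a sequence of shrinking time intervals.

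Several ingredients have a history. The slip produced by a Stokes layer is the streaming of Rayleigh \cite{Ray} and Nyborg \cite{Nyb}. Pumping by travelling waves goes back to Taylor \cite{Tay} (see also \cite{HF}). The use of Hardy's inequality for fields bounded by a small multiple of $1/{\rm dist}(x,\partial\Om)$ comes from Hopf's cut-off \cite{Hopf}. The enlargement of a control space by fast oscillations is the scheme of Agrachev and Sarychev \cite{AS} (see also \cite{Shi}), and potential flows chosen by a density argument are a standard tool since \cite{Coron}. The last step combines a power series expansion as in \cite{CC} with a time iteration of the kind surveyed in \cite{Mar}. The only controllability result that we take from the literature is the linear one of \cite{FGIP1}, in which all the components of the control are used.

The rest of the paper has four parts. Section 2 contains a stability lemma and the construction of the layers. Section 3 is devoted to global approximate controllability and Section 4 to local exact controllability. Theorem \ref{teo:main} is deduced in Section 5.

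\section{Some preliminary results}

In Sections 2 to 4 we assume that $T\le1$. After reducing $\Gamma$, we also assume that it is an open cube in some local coordinates of $\partial\Om$ defined near $\overline\Gamma$.

We set $d(x)={\rm dist}(x,\partial\Om)$ and
$$\cN(u)=u_t-\Delta u+(u\cdot\nabla)u.$$
The gradient and the divergence of the Riemannian manifold $\partial\Om$ are denoted by $\gS$ and $\dS$. A \emph{smooth flow} is a pair $(y,p)\in C^\infty(\overline Q)^{N+1}$ with $\cN(y)+\nabla p=0$ and $\nabla\cdot y=0$, whatever its boundary values. A \emph{bounded solution} of \eqref{eq:NS} is a weak solution in $C(\overline Q)^N\cap L^2(0,T;H^1(\Om)^N)$. If $g$ is smooth, the classical theory shows that a bounded solution is unique and that it is smooth in $\overline\Om\times(0,T]$, together with its pressure (see \cite{Sohr,Temam}).

Let $\cG$ be the space of fields in $C^\infty_c(\partial\Om\times(0,T))^N$ whose flux through each connected component of $\partial\Om$ is zero at every time. For an open set $O\subset\partial\Om$, let $\cG(O)$ be the subspace of fields supported in $O\times(0,T)$. Its tangential and normal elements form two subspaces $\Gt(O)$ and $\Gn(O)$, and $\cG(O)=\Gt(O)+\Gn(O)$. Finally, $\cG_0$ consists of the elements of $\Gt(\partial\Om)$ which are, at every time, orthogonal in $L^2(\partial\Om)$ to the finite-dimensional space of Killing fields of $\partial\Om$.

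Our first result turns approximate solutions into exact ones. It is essential that $c_0$ does not depend on $M$.

\begin{Lemma}\label{lem:stab}
There exists $c_0=c_0(\Om)>0$, and for every $M>0$ there exist $\ve_0,C>0$ depending only on $\Om$ and $M$, with the following property. Let $\delta\in(0,1)$ and
$$u=u^\flat+\delta^{-1}\cos(t/\delta^2)\,Z,$$
where $u^\flat\in C(\overline Q)^N\cap L^2(0,T;H^1(\Om)^N)$ and $Z\in C^1(\overline Q)^N$ are divergence free and
$$|u^\flat|\le M+c_0/d,\qquad\|Z\|_{C^1(\overline Q)}\le c_0.$$
Assume that $\cN(u)+\nabla p=f+\nabla\cdot F$ for some $p$. Let $g\in C^\infty(\overline\Sigma)^N$ have zero flux through $\partial\Om$. Assume that $\rho=g-u|_\Sigma$ vanishes at $t=0$ and that
$$\ve:=\|f\|_\infty+\|F\|_\infty+\big(1+\|u^\flat\|_{L^6(Q)}\big)\|\rho\|_{C^2(\overline\Sigma)}\le\ve_0.$$
Then \eqref{eq:NS} with $y^0=u(0)$ has a bounded solution, and $\|y-u\|_\infty\le C\ve$.
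\end{Lemma}

The next proposition describes the layers created by travelling waves. The \emph{time support} of a function is the projection of its support on the time axis.

\begin{Proposition}\label{prop:wave}
Let $O\subset\partial\Om$ be open and connected, let $\cK\subset O$ be compact, let $\phi\in C^\infty(O)$ have no critical point, and let $K\ge2$ be an integer. Consider one of the three cases
\begin{itemize}
\item[\rm(a)] $L=\Gt(O)$ and $\cD q=(\dS q)\,\nu$;
\item[\rm(b)] $L=\Gn(O)$ and $\cD q=q$;
\item[\rm(c)] $L=\cG_0$ and $\cD q=q$.
\end{itemize}
There exist an integer $m\ge K$ and $\beta_0>0$ such that, for every smooth flow $(y,p)$, there is a constant $C$ with the following property. Let $\delta\in(0,1)$, and let $b$ be a smooth function with compact support in $\cK\times(0,T)$ and $\beta:=\|b\|_{C^m}\le\beta_0$. Then there are a divergence free field $w\in C^2(\overline Q)^N$, a function $\pi\in C^1(\overline Q)$ and $\ell\in L$, all vanishing outside the time support of $b$, such that
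\begin{gather}
|w|\le C+c_0/d,\qquad\|w\|_{L^6(Q)}\le C\delta^{-5/6},\qquad\|w\|_\infty\le C\delta^{-1}\beta,\label{eq:w1}\\
\|\cN(y+w)+\nabla(p+\pi)\|_\infty\le C\delta^K,\label{eq:w2}\\
\|w|_\Sigma-\ell-\cD(b^2\gS\phi)\|_{C^2(\overline\Sigma)}\le C(\delta\beta^2+\delta^K),\label{eq:w3}\\
\|\ell\|_{C^n(\overline\Sigma)}\le C\delta^{-2n-1}\beta\qquad(0\le n\le K).\label{eq:w4}
\end{gather}
In cases {\rm(a)} and {\rm(b)}, $\ell(t)$ is supported in a compact subset of $O$ which depends only on $O$ and $\cK$.
\end{Proposition}

The second proposition describes the layer created far from $\Gamma$ by an oscillating potential flow. For a symmetric $2$-tensor $Y$ on $\partial\Om$ we put
$$\cM(Y)=\tfrac12Y-\tfrac18({\rm tr}\,Y)\,I,$$
where $I$ is the metric of $\partial\Om$. Since $N-1\ne4$, the map $\cM$ is invertible.

\begin{Proposition}\label{prop:stokes}
Let $\psi\in C^\infty(\overline\Om)$ be harmonic, with $\partial_\nu\psi$ compactly supported in $\Gamma$. Let $a\in C^\infty_c(0,T)$ satisfy $\|a\nabla\psi\|_{C^1(\overline Q)}\le c_0$, and let $(y,p)$ be a smooth flow. Then there is a constant $C$ such that, for every $\delta\in(0,1)$, one can find a smooth divergence free field
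$$w=w^\flat+\delta^{-1}\cos(t/\delta^2)\,a\nabla\psi,$$
a smooth function $\pi$ and $\ell\in\cG(\Gamma)$, all vanishing for $t\notin{\rm supp}\,a$, with
\begin{gather*}
|w^\flat|\le C+c_0/d,\qquad\|w^\flat\|_{L^6(Q)}\le C\delta^{-5/6},\qquad\|\cN(y+w)+\nabla(p+\pi)\|_\infty\le C\delta,\\
\|w|_\Sigma-\ell-a^2\dS\cM(\gS\psi\otimes\gS\psi)\|_{C^2(\overline\Sigma)}\le C\delta.
\end{gather*}
\end{Proposition}

\subsection{Proof of Lemma \ref{lem:stab}}

Let $\mathbb P$ be the Leray projector and $\bA$ the Stokes operator in $L^6$. Let $\cS f$ be the solution of the evolution Stokes system with force $f$ and zero initial and boundary data. We use two known facts. The first is the maximal regularity estimate \cite{GS}
$$\|(\cS f)_t\|_{L^6(Q_t)}+\|\bA\cS f\|_{L^6(Q_t)}\le C\|f\|_{L^6(Q_t)},\qquad Q_t=\Om\times(0,t).$$
The second is that, in every $L^q$ with $1<q<\infty$, the domain of $\bA^{1/2}$ is the space of divergence free fields of $W^{1,q}_0(\Om)^N$ \cite{Giga}. By duality, $\bA^{-1/2}\mathbb P\nabla\cdot$ is bounded in $L^6$.

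\medskip\noindent{\bf Step 1.} \emph{Linear estimates.} We extend functions by zero for $t<0$ and set $D_hr(t)=r(t)-r(t-h)$ and
$$\|r\|_{X_t}=\|r\|_{L^6(0,t;W^{1,6}(\Om))}+\sup_{h>0}h^{-1/2}\|D_hr\|_{L^6(Q_t)}.$$
The mean oscillation of $r$ on a parabolic cylinder of radius $R$ of $\Om\times(-\infty,t)$ is at most $CR^{1-(N+2)/6}\|r\|_{X_t}$. Since $6>N+2$, Campanato's criterion gives
\begin{equation}\label{eq:emb}
\|r\|_{C(\overline{Q_t})}\le C\|r\|_{X_t}.
\end{equation}
In this step and the next one, constants depend only on $\Om$.

Let $v=\cS f$ and write $\|\cdot\|$ for the norm of $L^6(Q_t)$. We have $\|D_hv\|\le Ch\|f\|$ and $\|\bA D_hv\|\le C\|f\|$. By interpolation, $\|\bA^{1/2}D_hv\|\le Ch^{1/2}\|f\|$. Moreover $\|D_{h'}D_hv\|\le C\min(h,h')\|f\|$. As $\cS(\nabla\cdot F)=\bA^{1/2}\cS(\bA^{-1/2}\mathbb P\nabla\cdot F)$, these inequalities yield
\begin{equation}\label{eq:lin}
\|\cS(f+\nabla\cdot F)\|_{X_t}\le C(\|f\|+\|F\|),\qquad\|\cS D_hf\|_{X_t}\le Ch^{1/2}\|f\|.
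\end{equation}

\medskip\noindent{\bf Step 2.} \emph{The oscillating term.} Let $r\in X_t$, with no boundary condition, and let $G=Z\otimes r+r\otimes Z$. Set $c(t)=\delta^{-1}\cos(t/\delta^2)$ and $h=\pi\delta^2$. Since $c(t-h)=-c(t)$, we have
$$2cG=D_h(cG)+c\,D_hG.$$
Now $\|\nabla\cdot G\|\le Cc_0\|r\|_{X_t}$ and $\|D_hG\|\le Cc_0h^{1/2}\|r\|_{X_t}$. We apply the second estimate of \eqref{eq:lin} to $D_h(c\,\nabla\cdot G)$ and the first one to $\nabla\cdot(c\,D_hG)$. In both cases $h^{1/2}$ compensates for $\delta^{-1}$, so that
\begin{equation}\label{eq:osc}
\|\cS\nabla\cdot(cG)\|_{X_t}\le Cc_0\|r\|_{X_t}.
\end{equation}

\medskip\noindent{\bf Step 3.} \emph{Fixed point.} Let $\widehat\rho(t)$ be the solution of the steady Stokes system with no force and boundary value $\rho(t)$. Then $\widehat\rho(0)=0$ and $\|\widehat\rho\|_{X_T}+\|\widehat\rho_t\|_{L^6(Q)}\le C\|\rho\|_{C^2}$. The field $y=u+\widehat\rho+r$ solves \eqref{eq:NS} provided that
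$$r=-\cS\Big(f+\widehat\rho_t+\nabla\cdot\big[F+u\otimes(\widehat\rho+r)+(\widehat\rho+r)\otimes u+(\widehat\rho+r)\otimes(\widehat\rho+r)\big]\Big).$$
We solve this equation among the elements of $X_T$ that vanish on $\Sigma$. By \eqref{eq:emb}--\eqref{eq:osc}, the terms without $r$ have norm at most $C\ve$. Hardy's inequality $\|r/d\|_{L^6}\le C\|\nabla r\|_{L^6}$ and the same estimates give
$$\|\cS\nabla\cdot(u\otimes r+r\otimes u)\|_{X_t}\le C_1c_0\|r\|_{X_t}+C_1M\Big(\int_0^t\|r\|_{X_s}^6\,ds\Big)^{1/6},$$
with $C_1=C_1(\Om)$. We fix $c_0=1/(4C_1)$. If $\lambda$ is large in terms of $M$, this linear operator has norm at most $1/2$ for the equivalent norm $\sup_te^{-\lambda t}\|r\|_{X_t}$. The remaining terms are bilinear in $(\widehat\rho,r)$ or $(r,r)$, and are continuous by \eqref{eq:emb} and \eqref{eq:lin}. For small $\ve$, the contraction principle provides a solution with $\|r\|_{X_T}\le C\ve$. The lemma follows from \eqref{eq:emb}. \qed

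\subsection{Boundary layer profiles}\label{sec:profiles}

We fix a collar of $\partial\Om$ in which $d$ is smooth, and a function $\chi_0(d)$ with values in $[0,1]$, supported in the collar and equal to $1$ near $\partial\Om$. In the collar we set $\nu=\nabla d$, we split vectors as $W=W_{\rm tan}+W_\nu\nu$, and we extend functions defined on $\partial\Om$ as constants along the normals. Given a phase $\phi$, the vector $k=\nabla\phi$ is then orthogonal to $\nu$.

A \emph{profile} is a function $W(t,x,\theta,z)$ of $t\in[0,T]$, $x$ in the collar, $\theta\in\T=\R/2\pi\mathbb Z$ and $z\ge0$, which decays as $z\to\infty$. Its mean in $\theta$ is $\av W$, and $\widetilde W=W-\av W$. We put
$$W^\delta(t,x)=W\Big(t,x,\frac{\phi(x)}\delta-\frac t{\delta^2},\frac{d(x)}\delta\Big).$$
On profiles, $\nabla$ acts as $\delta^{-1}\nabla_*+\nabla_x$, where $\nabla_*=k\partial_\theta+\nu\partial_z$, and the time derivative acts as $-\delta^{-2}\partial_\theta+\partial_t$. We write $\Delta_*=|k|^2\partial_\theta^2+\partial_z^2$.

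If $\nabla_*\cdot W=0$, we define
$$B=-\int_z^\infty W_{\rm tan}\,dz',\qquad(\cR W)_i=\sum_j\partial_{x_j}(B_i\nu_j-\nu_iB_j).$$
We have $W=\partial_zB-(k\cdot\partial_\theta B)\nu$. Hence $(W+\delta\cR W)^\delta$ is the divergence of the antisymmetric matrix $\delta(B\otimes\nu-\nu\otimes B)^\delta$, and
\begin{equation}\label{eq:divfree}
\nabla\cdot(W+\delta\cR W)^\delta=0.
\end{equation}
Using $B\cdot\nu=0$ and $(\nu\cdot\nabla)\nu=0$, we also find
\begin{equation}\label{eq:normal}
\av{W_\nu}=0,\qquad\nu\cdot\cR W=\dS\int_z^\infty W_{\rm tan}\,dz'\quad\mbox{for }x\in\partial\Om,
\end{equation}
where $\dS$ is taken with $\theta$ and $z$ frozen.

\subsection{Proof of Proposition \ref{prop:wave}}

Here $x$ ranges over a compact neighborhood of the part of ${\rm supp}\,\chi_0(d)$ lying above $\cK$, on which $\kappa=|k|$ is bounded from above and from below. The direction of the wave is $e=k/\kappa$ in cases (a) and (c), and $e=\nu$ in case (b). The proof has four steps:
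\begin{itemize}
\item Step 1 solves the nonlinear problem for the leading profile.
\item Step 2 computes the mean flow of this profile.
\item Step 3 constructs the following profiles.
\item Step 4 adjusts the amplitude.
\end{itemize}

\noindent{\bf Step 1.} Let $H^j_\gamma=\{W:\ e^{\gamma z}W\in H^j(\T\times\R_+)\}$. We claim that, for some $\gamma>0$ independent of $x$, the operator
$$(W,P)\longmapsto\big(-\partial_\theta W-\Delta_*W+\nabla_*P,\ \nabla_*\cdot W,\ \widetilde W|_{z=0}\big)$$
is an isomorphism from $(H^4_\gamma)^N\times H^3_\gamma$ onto $(H^2_\gamma)^N\times H^3_\gamma\times\{G\in H^{7/2}(\T)^N:\av G=0\}$.

It acts separately on the means and on the oscillating parts. On the means it reduces to $(-\partial_z^2W+\nu\partial_zP,\ \partial_zW_\nu)$. This is inverted, for every $\gamma>0$, by integrating from $z=\infty$. On the oscillating parts, take first $\gamma=0$. We then have a Stokes problem with Dirichlet condition in a half cylinder, perturbed by the skew-symmetric term $\partial_\theta$. Poincar\'e's inequality holds and there is no compatibility condition, because all the functions have zero mean in $\theta$. The Lax-Milgram lemma and the regularity theory of the Stokes system give the isomorphism. Conjugation by $e^{\gamma z}$ changes the operator by $O(\gamma)$, which proves the claim.

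By the implicit function theorem, there is $a_0>0$ such that, for $|a|\le a_0$, the problem
\begin{equation}\label{eq:cell}
-\partial_\theta W-\Delta_*W+(W\cdot\nabla_*)W+\nabla_*P=0,\quad\nabla_*\cdot W=0,\quad\widetilde W|_{z=0}=a\,e\cos\theta
\end{equation}
has a unique small solution $(\mathcal W,\mathcal P)(a,x)$. It is smooth in $(a,x)$, it satisfies $\|\mathcal W\|_{H^4_\gamma}\le C_2|a|$, and the linearization of \eqref{eq:cell} at $\mathcal W$ is an isomorphism. Uniqueness has two consequences. Changing $a$ into $-a$ amounts to changing $\theta$ into $\theta+\pi$. Also, $\mathcal W$ takes its values in the plane spanned by $k$ and $\nu$, since reflecting these values in that plane preserves \eqref{eq:cell}.

\medskip\noindent{\bf Step 2.} We prove that, after reducing $a_0$,
\begin{equation}\label{eq:means}
\av{\mathcal W}|_{z=0}=a^2\sigma_0(a,x)\,k,\qquad\int_0^\infty\av{\mathcal W}\,dz=a^2\sigma_1(a,x)\,k,
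\end{equation}
where $\sigma_0$ and $\sigma_1$ are smooth, $\sigma_0>0$ for both choices of $e$, and $\sigma_1>0$ for $e=k/\kappa$.

The mean of \eqref{eq:cell} gives $\partial_z\av{\mathcal W}=\av{\mathcal W_\nu\mathcal W_{\rm tan}}$. At first order in $a$,
$$\mathcal W=a\Re\big[(f'k/\kappa-i\kappa f\nu)e^{i\theta}\big]+O(a^2).$$
Here $f(z)$ is a combination of $e^{-\kappa z}$ and $e^{-\mu z}$, with $\mu^2=\kappa^2-i$ and $\Re\mu>0$. Therefore $\partial_z\av{\mathcal W}=\frac12a^2\Im(f\overline{f'})\,k+O(a^3)$, and \eqref{eq:means} holds with
$$\sigma_j(0,x)=-\frac12\Im\int_0^\infty z^jf\overline{f'}\,dz,\qquad j=0,1.$$
Let $\xi=\kappa+\overline\mu$ and $\varrho=2\Re\mu$. Since $0<\arg\xi<\pi/4$, both $\xi^{-1}$ and $\xi^{-2}$ have negative imaginary part.

If $e=k/\kappa$, then $f=f_0:=(e^{-\kappa z}-e^{-\mu z})/(\mu-\kappa)$. We have $f_0'=-\kappa f_0+e^{-\mu z}$ and $f_0e^{-\overline\mu z}=(e^{-\xi z}-e^{-\varrho z})/(\varrho-\xi)$, so that
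$$\sigma_0(0,x)=-\frac12\Im\frac1{\xi\varrho}>0,\qquad\sigma_1(0,x)=-\frac12\Im\Big(\frac1{\xi\varrho^2}+\frac1{\xi^2\varrho}\Big)>0.$$
If $e=\nu$, then $f=if_1/\kappa$, where $f_1=e^{-\kappa z}+\kappa f_0$ and $f_1'=-\kappa f_1+\kappa e^{-\mu z}$. This gives
$$\sigma_0(0,x)=-\frac1{2\kappa}\Big(1+\frac\kappa\varrho\Big)\Im\frac1\xi>0.$$

\medskip\noindent{\bf Step 3.} Let $A(t,x)$ be a smooth amplitude with the same support as $\chi_0b$ and with $|A|\le a_0$. Let $J=K+4$ and $(W_0,P_0)=(\mathcal W,\mathcal P)(A(t,x),x)$. We look for
$$w=\sum_{j=0}^J\delta^{j-1}(W_j+\delta\cR W_j)^\delta,\qquad\pi=\sum_{j=0}^J\delta^{j-2}P_j^\delta,\qquad\nabla_*\cdot W_j=0.$$
This field is divergence free by \eqref{eq:divfree}. The residual $\cN(y+w)+\nabla(p+\pi)$ is a finite sum of powers $\delta^{j-3}$, $j\ge0$, multiplied by profiles. The coefficient of $\delta^{-3}$ vanishes by \eqref{eq:cell}. For $1\le j\le J$, the coefficient of $\delta^{j-3}$ is
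\begin{equation}\label{eq:orderj}
-\partial_\theta W_j-\Delta_*W_j+(W_0\cdot\nabla_*)W_j+(W_j\cdot\nabla_*)W_0+\nabla_*P_j+F_j.
\end{equation}
Here $F_j$ is a sum of linear and bilinear differential expressions in the $W_i$, $\cR W_i$ and $P_i$ with $i<j$. Their coefficients are smooth functions of $(t,x)$ which depend on $y$. Each of them contains at most two derivatives in $(\theta,z)$, none of which falls on a pressure. So $F_j$ has values in $(H^2_\gamma)^N$. By Step 1, exactly one pair $(W_j,P_j)$ cancels \eqref{eq:orderj} and satisfies
$$\nabla_*\cdot W_j=0,\qquad\widetilde W_j+\cR\widetilde W_{j-1}=0\quad\mbox{at }z=0.$$

By induction, $(W_j,P_j)$ is a smooth function, with values in $(H^4_\gamma)^N\times H^3_\gamma$, of $(t,x)$ and of finitely many derivatives of $A$ at $(t,x)$. It vanishes when all these derivatives vanish, and changing $A$ into $-A$ shifts $\theta$ by $\pi$. In particular the smooth functions
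$$S_j(t,x)=\av{W_j+\cR W_{j-1}}|_{z=0}\qquad(W_{-1}=0)$$
are even with respect to $A$. Hence there is $m$, depending only on $K$, such that for $\|A\|_{C^m}\le1$
\begin{equation}\label{eq:jets}
\|(W_j,P_j)\|_{C^{K+1}_{t,x}((H^4_\gamma)^N\times H^3_\gamma)}\le C\|A\|_{C^m},\qquad\|S_j\|_{C^K}\le C\|A\|^2_{C^m}.
\end{equation}
Recall that $H^{j+2}_\gamma$ embeds in $C^j$, with decay $e^{-\gamma z}$. The residual is therefore $O(\delta^{J-2})$, which gives \eqref{eq:w2}. We also get
\begin{equation}\label{eq:size}
|w|\le C_3\|A\|_\infty\,\delta^{-1}e^{-\gamma d/\delta}+C\|A\|_{C^m},
\end{equation}
where $C_3$ comes from Step 1 and does not depend on $y$. Finally,
\begin{equation}\label{eq:trace}
w|_\Sigma=\ell^{\rm osc}+\sum_{j=0}^J\delta^{j-1}S_j+\delta^J(\cR W_J)^\delta,\qquad\ell^{\rm osc}=\frac A\delta\cos\Big(\frac\phi\delta-\frac t{\delta^2}\Big)e,
\end{equation}
and the term $\delta^J(\cR W_J)^\delta$ is $O(\delta^{J-4})=O(\delta^K)$ in $C^2(\overline\Sigma)$.

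\medskip\noindent{\bf Step 4.} In case (a) we define $A$ by
$$A\sqrt{\sigma_1(A,x)}=\chi_0b.$$
This is possible if $\beta_0$ is small, and $\|A\|_{C^m}\le C_4\beta$ with $C_4$ independent of $y$. By \eqref{eq:normal} and \eqref{eq:means}, $S_0$ is tangential and $S_1\cdot\nu=\dS(b^2\gS\phi)$ on $\Sigma$. We take
$$\ell=\ell^{\rm osc}+\delta^{-1}S_0+(S_1)_{\rm tan}\in\Gt(O).$$
Then \eqref{eq:w3} and \eqref{eq:w4} follow from \eqref{eq:jets} and \eqref{eq:trace}.

In cases (b) and (c) we define $A$ by
$$A\sqrt{\sigma_0(A,x)}=\delta^{1/2}\chi_0b.$$
Now $\|A\|_{C^m}\le C_4\delta^{1/2}\beta$. On $\Sigma$ we have $\delta^{-1}S_0=b^2\gS\phi$, and $\|S_j\|_{C^2}\le C\delta\beta^2$ for $j\ge1$. In case (b) we fix $v_0\in C_c^\infty(O)$ with integral $1$, and we take $\ell=\ell^{\rm osc}-(\int_{\partial\Om}\ell^{\rm osc}\cdot\nu\,dS)\,v_0\nu$. In case (c) we obtain $\ell$ by subtracting from $\ell^{\rm osc}$ its orthogonal projection on the Killing fields. Since $\phi$ has no critical point, repeated integrations by parts show that these corrections are $O(\delta^K\beta)$ in $C^K(\overline\Sigma)$, if $m$ is large enough in terms of $K$. This gives \eqref{eq:w3} and \eqref{eq:w4} again.

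In all cases, \eqref{eq:w1} follows from \eqref{eq:size} and $\delta^{-1}e^{-\gamma d/\delta}\le1/(\gamma d)$, as soon as $C_3C_4\beta_0\le\gamma c_0$. None of the conditions on $m$ and $\beta_0$ involves $y$. \qed

\subsection{Proof of Proposition \ref{prop:stokes}}

We use Section \ref{sec:profiles} with $\phi=0$, and we take $s=-\theta=t/\delta^2$ as the periodic variable. The condition $\nabla_*\cdot W=0$ now means that $W$ is tangential. All the profiles below are smooth, are trigonometric polynomials in $s$, and decrease rapidly in $z$ with all their derivatives.

Let $\zeta_0\in C^\infty(\partial\Om;[0,1])$ vanish near ${\rm supp}\,\partial_\nu\psi$ and be equal to $1$ outside a compact subset of $\Gamma$. Let $\zeta=\chi_0\zeta_0$. The profiles will be supported in ${\rm supp}\,\zeta$. Near this set $\nu\cdot\nabla\psi=d\,\psi_1$, where $\psi_1$ is smooth. Since $\psi$ is harmonic, $\psi_1=-\dS\gS\psi$ at the boundary points.

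\medskip\noindent{\bf Step 1.} \emph{Construction.} We set $u_0=a\cos s\,\nabla\psi$ and look for
$$w=\sum_{j=0}^5\delta^{j-1}(u_j+W_j+\delta\cR W_j)^\delta,\qquad\pi=\sum_{j=0}^5(\delta^{j-3}p_j+\delta^{j-2}P_j)^\delta.$$
The fields $u_j(t,x,s)$ are defined for all $x\in\overline\Om$, are divergence free and have zero mean in $s$.

Let $\cL u=u_t-\Delta u+(y\cdot\nabla)u+(u\cdot\nabla)y$, the variable $s$ being frozen. In the part of the residual which contains no profile, the coefficient of $\delta^{j-3}$ is
\begin{equation}\label{eq:int}
\partial_su_j+\nabla p_j+f_j,\qquad f_j=\cL u_{j-2}+\sum_{i+l=j-1}(u_i\cdot\nabla)u_l,
\end{equation}
where terms with a negative index are zero. In the other part we replace $\delta^{-1}(u_0\cdot\nu)\partial_z$ by $a\psi_1\cos s\,z\partial_z$, which is the same operator when $z=d/\delta$. The coefficient of $\delta^{j-3}$ is then
\begin{equation}\label{eq:lay}
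\partial_sW_j-\partial_z^2W_j+\nu\,\partial_zP_j+F_j.
\end{equation}
Here $F_0=0$, and $F_j$ is a profile determined by $y$, by $u_0,\dots,u_j$, and by the $W_i$ and $P_i$ with $i<j$.

We determine $W_0,u_1,W_1,u_2,\dots$ in this order. For $j\ge1$ we set
$$u_j=\nabla h_j-\partial_s^{-1}\mathbb P\widetilde f_j,\qquad\Delta h_j=0\mbox{ in }\Om,\qquad\partial_\nu h_j=-\nu\cdot\cR\widetilde W_{j-1}|_{z=0}\mbox{ on }\partial\Om,$$
where $\partial_s^{-1}$ is the primitive with zero mean. The Neumann problem is solvable by \eqref{eq:normal}. With a suitable $p_j$, the expression \eqref{eq:int} reduces to $\mathbb P\av{f_j}$. This also holds for $j=0$.

Next we cancel \eqref{eq:lay}. Its normal component gives $P_j$, and the mean of its tangential component gives $\av{W_j}$, both by integration from $z=\infty$. Each nonzero Fourier mode of $W_j$ solves an ordinary differential equation in $z$. We take the decaying solution for which
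$$\widetilde W_j=-\zeta\,(u_j+\cR\widetilde W_{j-1})_{\rm tan}\quad\mbox{at }z=0.$$
In particular,
$$W_0=\zeta\,G\,(a\nabla\psi)_{\rm tan},\qquad G(s,z)=-\Re e^{is-\lambda z},\qquad\lambda=\frac{1+i}{\sqrt2}.$$
Thus $\delta^{-1}|W_0^\delta|\le c_0\delta^{-1}e^{-d/(\sqrt2\delta)}\le c_0/d$, and the bounds on $w^\flat$ follow.

\medskip\noindent{\bf Step 2.} \emph{The residual.} It is equal to $\sum_{j\le3}\delta^{j-3}\mathbb P\av{f_j}+O(\delta)$. We have $f_0=0$. Next, $f_1=\frac12\nabla|u_0|^2$, so that $u_1=\nabla h_1$. Then
$$f_2=\nabla(u_0\cdot u_1)+\cos s\,\cL(a\nabla\psi),\qquad u_2=\nabla h_2-\sin s\,\mathbb P\cL(a\nabla\psi).$$
Consequently $f_3$ is the sum of a gradient, of $\cL u_1$, and of $\sin s\cos s$ times a field independent of $s$. Hence $\mathbb P\av{f_j}=0$ for $j\le3$, and the residual is $O(\delta)$.

\medskip\noindent{\bf Step 3.} \emph{The trace.} By construction, the oscillating part of $(u_j+W_j+\cR W_{j-1})|_{z=0}$ defines an element of $\cG(\Gamma)$ for each $j\le5$. The means with $j\ge2$ and the term $\delta^5(\cR W_5)^\delta$ contribute $O(\delta)$ in $C^2(\overline\Sigma)$. As $\av{W_0}=0$, only the tangential field
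$$S=\av{W_1}|_{z=0}=\int_0^\infty z\,\av{F_1}_{\rm tan}\,dz$$
is left. It is enough to compute it at the points of $\partial\Om$ near which $\zeta=1$, since the rest can be put into $\ell$.

The terms of $F_1$ which are linear in $W_0$, with coefficients independent of $s$, have zero mean. The other terms are
\begin{gather*}
(W_0\cdot\nabla_x)u_0+(u_0\cdot\nabla_x)W_0+(W_0\cdot\nabla_x)W_0+\Theta\,\partial_zW_0,\\
\Theta=a\psi_1z\cos s+u_1\cdot\nu+\nu\cdot\cR W_0.
\end{gather*}
Let $U=a\gS\psi$. By \eqref{eq:normal} and the boundary condition on $h_1$,
$$\Theta=-\dS U\int_0^z(\cos s+G)\,dz'.$$
Hence $S=\alpha_1\nabla_UU+\alpha_2\,U\dS U$, where $\nabla_UU$ is the covariant derivative on $\partial\Om$ and
\begin{align*}
\alpha_1&=\int_0^\infty z\,\av{2G\cos s+G^2}\,dz=\int_0^\infty z\Big(\frac12e^{-\sqrt2z}-\Re e^{-\lambda z}\Big)dz=\frac14,\\
\alpha_2&=-\frac12\Re\int_0^\infty z\Big(z-\frac{1-e^{-\lambda z}}\lambda\Big)\overline\lambda e^{-\overline\lambda z}\,dz=-\frac12\Re\Big(2i+i\Big(i-\frac12\Big)\Big)=\frac12.
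\end{align*}
(For $N=2$ one recognizes Rayleigh's coefficient $3/4$.) Since $U$ is a gradient, $\nabla_UU=\frac12\gS|U|^2$. Together with $\dS(U\otimes U)=\nabla_UU+U\dS U$, this gives $S=\dS\cM(U\otimes U)$. \qed

\section{Global approximate controllability}

A \emph{free trajectory} is the velocity of a smooth flow which vanishes on $\Sigma$. This section is devoted to the following result.

\begin{Proposition}\label{prop:approx}
Let $y^*$ and $\overline y$ be free trajectories, and let $L=\Gt(\Gamma)$ or $L=\Gn(\Gamma)$. For every $\ve>0$, there is $g\in L$ such that \eqref{eq:NS} with $y^0=y^*(0)$ has a bounded solution with $\|y(T)-\overline y(T)\|_\infty<\ve$.
\end{Proposition}

We fix $y^0=y^*(0)$. We call $g\in\cG$ \emph{admissible} if \eqref{eq:NS} has a bounded solution, which we denote by $y_g$. It coincides with $y^*$ near $t=0$, so it is the velocity of a smooth flow.

Let $L$ be any linear subspace of $\cG$. We define $E(L)$ as the set of all $h\in\cG$ with the following property: for every admissible $g\in\cG$ and every $\ve>0$, there is $\ell\in L$ such that $g+h+\ell$ is admissible and
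$$\|y_{g+h+\ell}(T)-y_g(T)\|_\infty<\ve.$$
In other words, the effect of $h$ can always be compensated by an element of $L$.

\begin{Lemma}\label{lem:E}
The set $E(L)$ contains $L$, is stable under addition, and is closed in $\cG$ for the norm of $C^2(\overline\Sigma)$. If a linear subspace $L'$ is contained in $E(L)$, then $E(L')\subset E(L)$.
\end{Lemma}

\noindent{\bf Proof:} For $h\in L$, take $\ell=-h$. For a sum, apply the definition twice. Suppose that $h_n\in E(L)$ tends to $h\in\cG$ and that $g$ is admissible. By Lemma \ref{lem:stab} with $u=y_g$, the datum $g+h-h_n$ is admissible for large $n$, and its final state tends to $y_g(T)$. Applying the definition to this datum and to $h_n$, we get $h\in E(L)$.

Finally, let $h\in E(L')$. We first pass from $g$ to $g+h+\ell'$, with $\ell'\in L'$. Since $-\ell'\in E(L)$, we can then pass to $g+h+\ell$, with $\ell\in L$. \qed

\begin{Lemma}\label{lem:waves}
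Let $O\subset\partial\Om$ be open and let $q\in\Gt(O)$. Then
$$(\dS q)\,\nu\in E(\Gt(O)),\qquad q\in E(\Gn(O)),\qquad q\in E(\cG_0).$$
\end{Lemma}

\noindent{\bf Proof:} The three statements say that $\cD q\in E(L)$ in the three cases of Proposition \ref{prop:wave}. By a partition of unity, we may assume that $O$ is a connected coordinate patch. Write $q=\sum_lq_l\gS x_l$. If $\chi\in C_c^\infty(O\times(0,T))$ is equal to $1$ on the support of $q$, then
\begin{equation}\label{eq:squares}
q=\sum_{l=1}^{N-1}\Big[\Big(\frac{\chi+q_l}2\Big)^2\gS x_l+\Big(\frac{\chi-q_l}2\Big)^2\gS(-x_l)\Big].
\end{equation}
So we may assume that $q=b^2\gS\phi$. Let $m$ and $\beta_0$ be given by Proposition \ref{prop:wave} for $K=2$. Since $b^2$ is the sum of $n$ copies of $(b/\sqrt n)^2$, we may also assume that $\|b\|_{C^m}\le\beta_0$. This reduction is legitimate because $m$ and $\beta_0$ do not depend on the flow.

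Let $g$ be admissible, and let $w$ and $\ell$ be given by Proposition \ref{prop:wave} for $y=y_g$. We apply Lemma \ref{lem:stab} to $u=y_g+w$, with $Z=0$ and boundary datum $g+\cD q+\ell$. By \eqref{eq:w1}--\eqref{eq:w3}, $M$ can be chosen independently of $\delta$, and the quantity $\ve$ of that lemma is $O(\delta^{1/6})$. For small $\delta$ this datum is therefore admissible. As $w(T)=0$, its final state is $y_g(T)+O(\delta^{1/6})$. \qed

\begin{Lemma}\label{lem:spread}
We have $\cG_0\subset E(\cG(\Gamma))$.
\end{Lemma}

\noindent{\bf Proof:} For $a\in C_c^\infty(0,T)$ and $\eta\in C^\infty(\partial\Om)$, let
$$h[a,\eta]=a^2\dS\cM(\gS\eta\otimes\gS\eta).$$

\noindent{\bf Step 1.} Let $\psi$ be as in Proposition \ref{prop:stokes}. Then $h[a,\psi]\in E(\cG(\Gamma))$. Indeed, after splitting $a^2$ into equal parts, we may assume that $\|a\nabla\psi\|_{C^1}\le c_0$. We then argue as in the last proof, using Proposition \ref{prop:stokes} and Lemma \ref{lem:stab} with $u^\flat=y_g+w^\flat$ and $Z=a\nabla\psi$.

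\medskip\noindent{\bf Step 2.} Let $\Gamma'\Subset\Gamma$ be open and nonempty. The traces of the smooth harmonic functions $\psi$ with ${\rm supp}\,\partial_\nu\psi\subset\Gamma'$ are dense in the Fr\'echet space $C^\infty(\partial\Om\setminus\overline{\Gamma'})$. To see this, let $\mathfrak m$ be a distribution with compact support in $\partial\Om\setminus\overline{\Gamma'}$ which annihilates them. It annihilates the constants, so there is a harmonic function $\Psi$ with $\partial_\nu\Psi=\mathfrak m$. This function is smooth up to $\Gamma'$. By Green's formula,
$$\int_{\Gamma'}\Psi\,\partial_\nu\psi\,dS=\langle\mathfrak m,\psi\rangle=0.$$
Here $\partial_\nu\psi$ is any element of $C_c^\infty(\Gamma')$ with zero integral, so $\Psi$ is constant on $\Gamma'$. Since also $\partial_\nu\Psi=0$ on $\Gamma'$, unique continuation shows that $\Psi$ is constant in $\Om$. Thus $\mathfrak m=0$, and the density follows from the Hahn-Banach theorem.

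Now let $\eta\in C^\infty(\partial\Om)$ and let $\psi_n\to\eta$ in this sense. Take a smooth function $\zeta$ which vanishes near $\overline{\Gamma'}$ and is equal to $1$ outside a compact subset of $\Gamma$. Multiplication by $\zeta$ changes a tangential datum by an element of $\cG(\Gamma)$, and $\zeta h[a,\psi_n]\to\zeta h[a,\eta]$ in $C^2$. By Lemma \ref{lem:E}, $h[a,\eta]\in E(\cG(\Gamma))$.

\medskip\noindent{\bf Step 3.} Let $X$ be a smooth tangent field orthogonal to the Killing fields. The composition of $\dS$ with the symmetrized covariant derivative is an elliptic self-adjoint operator, and its kernel is the space of Killing fields. Hence $X=\dS\cM(Y)$ for some smooth symmetric tensor $Y$. Adding a constant multiple of $I$ to $Y$ does not change $X$, so we can take $Y$ positive definite. By Nash's embedding theorem \cite{Nash}, $Y$ is then a finite sum $\sum_i\gS\eta_i\otimes\gS\eta_i$ with smooth functions $\eta_i$. By Step 2, $a^2X\in E(\cG(\Gamma))$.

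The same holds for $-X$, and every $c\in C_c^\infty(0,T)$ is a difference of two squares as in \eqref{eq:squares}. So $c(t)X(x)\in E(\cG(\Gamma))$. Finite sums of such products are dense in $\cG_0$ for the $C^2$ norm, as one sees by mollifying in time and taking Riemann sums. Lemma \ref{lem:E} ends the proof. \qed

\medskip
The last lemma deals with controls acting on the whole boundary. This case is known \cite{CF,FI}. We give a proof because we need data in $\cG$.

\begin{Lemma}\label{lem:galileo}
For every $\ve>0$ there is an admissible $g\in\cG$ with $\|y_g(T)-\overline y(T)\|_\infty<\ve$.
\end{Lemma}

\noindent{\bf Proof:} The fields $y^*$ and $\overline y$ have no flux through any component of $\partial\Om$. They therefore have stream functions ($N=2$) or vector potentials ($N=3$) which are smooth in $\overline Q$. Extending these potentials, we extend both fields to smooth divergence free fields on $\R^N\times[0,T]$, supported in a ball $B_R\supset\overline\Om$. We extend the pressures with the same support. Fix $X_1\in\R^N$ with $|X_1|>2R$. The field
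$$v(t,x)=y^*(t,x)+\overline y(t,x+X_1)$$
solves the Navier-Stokes system in $\R^N$ with a smooth compactly supported force $f$, and $f$ vanishes on $\Om\cup(\Om-X_1)$.

For small $\tau$, let $\chi_\tau(t)\in[0,1]$ be smooth, equal to $0$ for $|t-T/3|\le\tau$ and to $1$ for $|t-T/3|\ge2\tau$. As $\tau\to0$, $\chi_\tau f$ tends to $f$ in $L^1(0,T;H^j(\R^N))$ for every $j$. We use the continuous dependence of smooth solutions on the force. For small $\tau$, the solution $v_\tau$ with force $\chi_\tau f$ and initial value $v(0)$ exists on $[0,T]$, and $v_\tau\to v$ in $C([0,T];H^j(\R^N))$ for every $j$. On $[T/2,T]$ the equation gives the convergence of all the time derivatives too.

Let $X(t)$ be smooth, equal to $0$ for $t\le T/3-\tau$ and to $X_1$ for $t\ge T/3+\tau$. If $p_\tau$ is the pressure of $v_\tau$, set
$$u_\tau(t,x)=v_\tau(t,x-X(t))+X'(t),\qquad q_\tau(t,x)=p_\tau(t,x-X(t))-X''(t)\cdot x.$$
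The force $\chi_\tau(t)f(t,x-X(t))$ vanishes for $x\in\Om$, so $(u_\tau,q_\tau)$ is a smooth flow in $Q$. Moreover $u_\tau=y^*$ near $t=0$, and $u_\tau\to\overline y$ in $C^\infty(\overline\Om\times[T/2,T])$.

Let $\chi(t)$ be smooth, equal to $1$ on $[0,2T/3]$ and to $0$ near $T$, and let $g=\chi u_\tau|_\Sigma$. Since $u_\tau$ is divergence free in $\R^N$, we have $g\in\cG$. On $(0,T/2)$ the corresponding solution is $u_\tau$. On $(T/2,T)$ we apply Lemma \ref{lem:stab} to $\overline y+\chi(u_\tau-\overline y)$. This field has trace $g$ and final value $\overline y(T)$, and its residual tends to $0$ with $\tau$. \qed

\medskip\noindent{\bf Proof of Proposition \ref{prop:approx}:} A function with compact support and zero integral in a cube is the divergence of a compactly supported field, obtained by integrating in one variable at a time. Hence every element of $\Gn(\Gamma)$ has the form $(\dS q)\nu$ with $q\in\Gt(\Gamma)$. The same is true with $\partial\Om$ in place of $\Gamma$, by solving the Laplace-Beltrami equation on each component. Lemmas \ref{lem:waves} and \ref{lem:spread} therefore give, for both choices of $L$,
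$$\cG(\Gamma)\subset E(L),\qquad\cG_0\subset E(\cG(\Gamma)),\qquad\Gt(\partial\Om)\subset E(\cG_0),\qquad\cG\subset E(\Gt(\partial\Om)).$$
By Lemma \ref{lem:E}, $E(L)=\cG$. Let $g$ be given by Lemma \ref{lem:galileo} and take $h=-g$ in the definition of $E(L)$. We obtain an admissible $\ell\in L$ whose final state is as close to $y_g(T)$ as we wish. \qed

\section{Local exact controllability}

In this section we fix a free trajectory $\overline y$, on which the constants may depend. The pair $(L,\cD)$ is that of case (a) or (b) of Proposition \ref{prop:wave}, with $O=\Gamma$. We denote by $\phi_1,\dots,\phi_{2N-2}$ the coordinates of $\Gamma$ and their opposites. All initial states belong to $V\cap C^\infty(\overline\Om)^N$.

\begin{Proposition}\label{prop:local}
There exists $\ve_*>0$ such that, whenever $\|y^0-\overline y(0)\|_\infty\le\ve_*$, there is $g\in L$ for which \eqref{eq:NS} has a bounded solution with $y(T)=\overline y(T)$.
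\end{Proposition}

We do not prove that the linearized system is controllable with controls in $L$. We control it with all the components, and the missing ones are then produced by layers. On an interval $I=(t_0,t_0+\tau)\subset(0,T)$, this system reads
\begin{equation}\label{eq:linear}
\left\{\begin{array}{ll}
z_t-\Delta z+\nabla\cdot(\overline y\otimes z+z\otimes\overline y)+\nabla p=0&\mbox{ in }\Om\times I,\\
\nabla\cdot z=0&\mbox{ in }\Om\times I,\\
z=h&\mbox{ on }\partial\Om\times I,\\
z(t_0)=z^0&\mbox{ in }\Om.
\end{array}\right.
\end{equation}

The following result comes from \cite{FGIP1}. It is the dual form of the observability inequality given by the Carleman estimate of that paper (Theorem 1 there), whose weights behave like $t^{-4}(\tau-t)^{-4}$ and which holds for $s\ge C(\tau^4+\tau^8)$.

\begin{Lemma}\label{lem:FGIP}
Let $\Om'$ be a smooth bounded connected open set, let $\omega\subset\Om'$ be open and nonempty, and let $0<\tau\le1$. Let $\overline y$ be a divergence free field vanishing on $\partial\Om'$, with $\overline y$ and $\overline y_t$ bounded. Consider the first two equations of \eqref{eq:linear} in $\Om'$, with zero boundary values and a right-hand side $f$. Every initial state $z^0$ in the space $H$ of $\Om'$ can be driven to zero in time $\tau$ by a force $f$ supported in $\omega$, with $\|f\|_{L^2}\le e^{C/\tau^4}\|z^0\|_{L^2}$. The constant $C$ depends only on $\Om'$, $\omega$ and the bounds on $\overline y$ and $\overline y_t$.
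\end{Lemma}

We deduce from it a linear control which has the form required by Proposition \ref{prop:wave}.

\begin{Lemma}\label{lem:linear}
There is a compact set $\cK\subset\Gamma$, and for every integer $m\ge2$ a constant $C_m\ge1$, with the following property. Let $\Lambda\ge\exp(C_m\tau^{-4})$ and $\|z^0\|_\infty\le\ve$. Then there are $\ell_0\in L$ and smooth functions $b_1,\dots,b_{2N-2}$, all compactly supported in $\cK\times I$, such that the $b_i$ have disjoint time supports and the solution of \eqref{eq:linear} with
$$h=\ell_0-\sum_i\cD(b_i^2\gS\phi_i)$$
satisfies
$$\|z\|_\infty+\|\ell_0\|_{C^m}+\sum_i\|b_i\|_{C^m}^2\le\Lambda^{C_m}\ve,\qquad\|z(t_0+\tau)\|_\infty\le\Lambda^{-1}\ve.$$
\end{Lemma}

\noindent{\bf Proof:} By translation and homogeneity, we take $t_0=0$ and $\ve=1$. If $C_m$ is large, all the quantities of the form $C\tau^{-C}$ or $Ce^{C/\tau^4}$ which occur below are smaller than $\Lambda$.

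\medskip\noindent{\bf Step 1.} \emph{Two estimates for \eqref{eq:linear}.} The Stokes semigroup is bounded for the uniform norm on continuous divergence free fields vanishing on $\partial\Om$ \cite{AG}. Subtracting $e^{-t\bA}z^0$ from $z$ and using the linear part of the proof of Lemma \ref{lem:stab}, we obtain, for $h\in\cG$ supported in $\partial\Om\times I$,
\begin{equation}\label{eq:sup}
\|z\|_\infty\le C(\|z^0\|_\infty+\|h\|_{C^2}).
\end{equation}
Next, let $\|\cdot\|_*$ be the dual norm of $C^1(\partial\Om\times\overline I)^N$. If $z$ is a solution of finite energy with $z^0=0$, and if $h=0$ for $t>3\tau/4$, then
\begin{equation}\label{eq:weak}
\|z(\tau)\|_\infty\le C\tau^{-C}\|h\|_*.
\end{equation}
Indeed, let $(\vp,\pi)$ solve the adjoint system with zero boundary values and $\vp(7\tau/8)=\vp^0\in H$, the pressure having zero mean. Then
$$\int_\Om z(7\tau/8)\cdot\vp^0\,dx=\int_0^{3\tau/4}\!\!\int_{\partial\Om}h\cdot(\partial_\nu\vp-\pi\nu)\,dS\,dt.$$
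We iterate the $L^2$ regularity estimates of the Stokes system, with cut-off functions in time. This bounds the $C^1$ norm of $\partial_\nu\vp-\pi\nu$ for $t\le3\tau/4$ by $C\tau^{-C}\|\vp^0\|_{L^2}$. In the same way it bounds $\|z(\tau)\|_\infty$ by $C\tau^{-C}\|z(7\tau/8)\|_{L^2}$. Estimate \eqref{eq:weak} follows.

\medskip\noindent{\bf Step 2.} \emph{A smooth control with all the components.} Push a compact part of $\Gamma$ outwards, so as to obtain a smooth domain $\Om'\supset\Om$, and take a ball $\omega\subset\Om'\setminus\overline\Om$. We let $z$ evolve freely until $\tau/4$. We then extend $z(\tau/4)$ and $\overline y$ by zero and apply Lemma \ref{lem:FGIP} on $(\tau/4,\tau/2)$. The restriction to $\Om$ solves \eqref{eq:linear} and vanishes for $t\ge\tau/2$. Its boundary value $h_0$ has zero flux and is supported in $\cK_0\times[\tau/4,\tau/2]$, for a fixed compact set $\cK_0\subset\Gamma$. By the energy estimate, $\|h_0\|_{L^2}\le\Lambda$.

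We mollify at scale $\Lambda^{-5}$, in time and in the coordinates of $\Gamma$, the tangential components of $h_0$ and the density $(h_0\cdot\nu)\,dS$. This preserves the zero flux. We get $h_1\in\cG(\Gamma)$ with $\|h_1-h_0\|_*\le C\Lambda^{-4}$ and $\|h_1\|_{C^m}\le\Lambda^{C(m)}$.

\medskip\noindent{\bf Step 3.} \emph{Decomposition.} We write $h_1=\ell_0-\cD q$ with $\ell_0\in L$ and $q\in\Gt(\Gamma)$. In case (a), $\ell_0=(h_1)_{\rm tan}$ and we solve $\dS q=-h_1\cdot\nu$ by integration in the cube. In case (b), $q=-(h_1)_{\rm tan}$. We use \eqref{eq:squares} with a cut-off function supported in $\cK\times[\tau/8,3\tau/4]$, for a fixed compact set $\cK\subset\Gamma$. This gives $q=\sum_iB_i^2\gS\phi_i$, with $\|B_i\|_{C^m}\le\Lambda^{C(m)}$.

Let $\chi_i$ be smooth $1$-periodic functions with disjoint supports and $\int_0^1\chi_i^2=1$, and set
$$b_i(t,x)=\chi_i(\Lambda^rt)\,B_i(t,x).$$
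The function $\chi_i^2-1$ has a bounded primitive. An integration by parts in time therefore gives
$$\|h-h_1\|_*\le C\Lambda^{-r}\sum_i\|B_i\|_{C^2}^2\le\Lambda^{-4},$$
if $r$ is large in terms of $m$. By \eqref{eq:weak} applied to $h-h_0$, we have $\|z(\tau)\|_\infty\le\Lambda^{-1}$. The norms of $\ell_0$ and $b_i$ in $C^m$ and of $h$ in $C^2$ are bounded by a power of $\Lambda$. By \eqref{eq:sup}, so is $\|z\|_\infty$. \qed

\medskip
We return to the nonlinear system and reduce the distance to $\overline y$ superlinearly.

\begin{Lemma}\label{lem:step}
There is a compact set $\cK'\subset\Gamma$, and for every integer $n\ge2$ there are $c_n,R_n>0$, with the following property. Assume that
$$\|y^0-\overline y(t_0)\|_\infty\le\ve\le\exp(-R_n\tau^{-4}).$$
Then there is $g\in L$, compactly supported in $\cK'\times I$, such that the Navier-Stokes system on $I$ with $y(t_0)=y^0$ has a bounded solution satisfying
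$$\|g\|_{C^n}+\|y-\overline y\|_{L^\infty(\Om\times I)}\le\ve^{1/4},\qquad\|(y-\overline y)(t_0+\tau)\|_\infty\le\ve^{1+c_n}.$$
\end{Lemma}

\noindent{\bf Proof:} Let $K=16(2n+1)$ and $\alpha=2/K$. Let $m$ and $\beta_0$ be given by Proposition \ref{prop:wave} for this $K$, the set $\cK$ of Lemma \ref{lem:linear} and all the phases $\phi_i$. We choose
$$\delta=\ve^\alpha,\qquad c_n=\frac\alpha{8C_m},\qquad\Lambda=\ve^{-2c_n},$$
so that $\delta^K=\ve^2$, $\delta^{-2n-1}=\ve^{-1/8}$ and $\Lambda^{C_m}=\ve^{-\alpha/4}$. If $R_n$ is large, then $\ve$ is as small as we need, and Lemma \ref{lem:linear} applies to $z^0=y^0-\overline y(t_0)$. It provides $z$, $\ell_0$ and $b_i$ with
$$\|z\|_\infty+\|\ell_0\|_{C^m}+\sum_i\|b_i\|^2_{C^m}\le\ve^{1-\alpha/4},\qquad\|z(t_0+\tau)\|_\infty\le\ve^{1+2c_n}.$$
Let $w_i$ and $\ell_i$ be given by Proposition \ref{prop:wave} for the flow $\overline y$, the phase $\phi_i$ and the function $b_i$. We set
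$$w=\sum_iw_i,\qquad u=\overline y+z+w,\qquad g=\ell_0+\sum_i\ell_i\in L.$$
By \eqref{eq:w1} and \eqref{eq:w4},
$$\|w\|_\infty\le C\ve^{1/2-9\alpha/8},\qquad\|g\|_{C^n}\le C\ve^{3/8-\alpha/8}.$$
The $w_i$ have disjoint time supports, so they do not interact. By \eqref{eq:w2} and \eqref{eq:linear}, $\cN(u)+\nabla p=f+\nabla\cdot F$ for some $p$, with
$$\|f\|_\infty\le C\ve^2,\qquad F=z\otimes z+z\otimes w+w\otimes z.$$
Since $\alpha\le1/40$, we have $\|F\|_\infty\le C\ve^{1+3\alpha/4}$. The terms $\cD(b_i^2\gS\phi_i)$ in the traces of $z$ and $w$ cancel. Hence, by \eqref{eq:w3},
$$\|g-u|_\Sigma\|_{C^2}\le C(\delta\,\ve^{1-\alpha/4}+\delta^K)\le C\ve^{1+3\alpha/4}.$$
Lemma \ref{lem:stab}, with $Z=0$ and $M=\|\overline y\|_\infty+1$, gives a solution with $\|y-u\|_\infty\le C\ve^{1+3\alpha/4}$. As $w(t_0+\tau)=0$, both estimates follow for small $\ve$. \qed

\medskip\noindent{\bf Proof of Proposition \ref{prop:local}:} Let $I_0,I_1,\dots$ be consecutive intervals, starting at $t=0$, of lengths $\tau_j=\frac12T(j+1)^{-2}$. They accumulate at a time $T_*<T$. On $I_j$ we apply Lemma \ref{lem:step} with $\ve=e^{-\lambda_j}$ and an index $n(j)$, where
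$$\lambda_{j+1}=(1+c_{n(j)})\lambda_j.$$
To choose these indices, let
$$R_n'=16R_nT^{-4}\sup_{i\ge0}\,(i+1)^8(1+c_n)^{-i}.$$
If $\lambda_j\ge R_n'(j+1)^8$, then $(1+c_n)^i\lambda_j\ge R_n\tau_{j+i}^{-4}$ for all $i\ge0$. The index $n$ can then be used on $I_j$ and on all the later intervals. We take $\lambda_0=R'_2$ and $\ve_*=e^{-\lambda_0}$, and we start with $n=2$. We replace $n$ by $n+1$ at the first later step at which $\lambda_j\ge R'_{n+1}(j+1)^8$. Such a step exists, because $\lambda_j$ grows geometrically as long as $n$ is unchanged.

Thus $n(j)\to\infty$ and $\lambda_j\to\infty$. The resulting control tends to zero with all its derivatives as $t\to T_*$, so its extension by zero belongs to $L$. Moreover $y-\overline y$ tends to zero uniformly as $t\to T_*$, and $y\in L^2(0,T_*;H^1(\Om)^N)$ by the energy estimate. Setting $y=\overline y$ on $[T_*,T]$, we obtain the required bounded solution. \qed

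\section{Proof of Theorem \ref{teo:main}}

Let $y^0\in V$. Choose $T_1\le\min(1,T/3)$ so small that the uncontrolled strong solution $y^*$ starting from $y^0$ exists on $[0,2T_1]$. Both $y^*$ and $\overline y$ are smooth for positive times. Sections 3 and 4 can therefore be applied on $(T_1,2T_1)$ and $(2T_1,3T_1)$ respectively, with either tangential or normal controls.

Let $\ve_*$ be given by Proposition \ref{prop:local} on $(2T_1,3T_1)$. On $(0,T_1)$ we take $g=0$, so that $y=y^*$. On $(T_1,2T_1)$, Proposition \ref{prop:approx} gives a control for which
$$\|y(2T_1)-\overline y(2T_1)\|_\infty<\ve_*.$$
The state $y(2T_1)$ is smooth and belongs to $V$. On $(2T_1,3T_1)$, Proposition \ref{prop:local} gives a control for which $y(3T_1)=\overline y(3T_1)$. After $3T_1$ we take $g=0$ and $y=\overline y$.

Each piece of the control is smooth and vanishes near the ends of its interval. Hence $g\in C_c^\infty(\Gamma\times(0,T))^N$, and it has the required direction. The solution is strong on $(0,T)$, is smooth for $t>0$, and satisfies $y(T)=\overline y(T)$. Theorem \ref{teo:main} is proved. \qed

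\medskip
To obtain Corollary \ref{cor:approx}, choose $\tau\in(0,T)$ so small that the uncontrolled strong solution $\overline y$ with $\overline y(T-\tau)=y^1$ exists up to time $T$ and satisfies $\|\overline y(T)-y^1\|_V<\ve$. Then apply Theorem \ref{teo:main} on $(0,T-\tau)$ with the target $0$, and on $(T-\tau,T)$ with the target $\overline y$.

\end{document}
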